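# On the finiteness of singularities in three-dimensional Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a neck singularity of Ricci flow is either isolated in space-time or surrounded by an open set which pinches at the same instant. No Type I bound, symmetry or genericity is assumed. As a consequence, every three-dimensional singular Ricci flow has only finitely many singular times in each bounded interval, and each of its time-slices has finitely many components.

## 1 Introduction

Consider a solution of Hamilton's Ricci flow
$$\partial_t g=-2\,\mathrm{Ric}_{g(t)}$$
on a closed manifold $M^n$, defined on a maximal interval $[0,T)$ with $T<\infty$. Its **singular set** $\Sigma$ consists of the points near which the curvature is unbounded as $t\to T$. Under the Type I bound $|\mathrm{Rm}|\le C/(T-t)$, Enders, Müller and Topping [EMT] proved that blow-ups at points of $\Sigma$ are nontrivial shrinking solitons, and that the volume of $\Sigma$ tends to zero. Here we drop the Type I bound and ask how many singularities there can be.

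In dimension three, Perelman's description of $M\setminus\Sigma$ [P2] allows infinitely many components, the so-called double horns. Kleiner and Lott [KL1] continued the flow through its singularities as a **singular Ricci flow** $\mathcal M$, a space-time with time-slices $\mathcal M_t$, and Bamler and Kleiner [BK1] showed that this continuation is unique. A time is **singular** if the curvature is unbounded in every time interval around it. A basic question is whether singular times can accumulate.

The singular times are known to have Minkowski dimension at most $1/2$ [KL2]. Fang and Li [FL] proved rectifiability of the cylindrical part of the singular set, and Bamler and Lai [BL] obtained fine asymptotics for cylindrical flows. Isolated neckpinches, nondegenerate and degenerate, have been analysed under rotational symmetry [AK, AIK]. For mean curvature flow in $\mathbb R^3$, finiteness is known for generic initial data [Sz, DHS]. Its classical model is finite-point blow-up for the one-dimensional semilinear heat equation [CMa].

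Let $m=n-1\ge2$, and let $(S,g_S)$ be the round $m$-sphere with $\mathrm{Ric}=\frac12g_S$. Write $\bar g_t=dx^2+|t|g_S$ for the shrinking cylinder on $\mathbb R\times S$, and $\bar g=\bar g_{-1}$.

**Definition 1.1.** A point $p$ at time $t$ is the **centre of a $\delta$-neck at scale $\sqrt\tau$** if there is a local diffeomorphism $\Phi$ from $(-1/\delta,1/\delta)\times S$ into the time-slice such that $p\in\Phi(\{0\}\times S)$ and $\tau^{-1}\Phi^*g(t)$ is $\delta$-close to $\bar g$ in $C^{[1/\delta]}$.

A **neck singularity** is a pair $(\gamma,t_0)$, where $\gamma$ is a worldline with the following property. For every $\delta>0$ there is $\tau_\delta>0$ such that $\gamma(t_0-\tau)$ is the centre of a $\delta$-neck at scale $\sqrt\tau$ whenever $0<\tau\le\tau_\delta$. A family of neck singularities is **uniform** if $\tau_\delta$ can be chosen the same for all its members. Two neck singularities are **equivalent** if they have the same time $t_0$ and $d_t(\gamma(t),\gamma'(t))=O(\sqrt{t_0-t})$.

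Thus $\gamma$ is a point whose blow-up, in the sense of [EMT], is the cylinder or a quotient of it. Type II neckpinches are included. A closed component of a time-slice is called **collapsing** if all worldlines through it are neck singularities with the same time, as for the shrinking $S^2\times S^1$. We identify collapsing components that are related by the flow.

**Theorem 1.2.** *Let $\mathcal M$ be a three-dimensional singular Ricci flow with compact initial slice, and let $T<\infty$. Then*

1. *there are only finitely many singular times in $[0,T]$;*
2. *every time-slice has finitely many connected components;*
3. *apart from finitely many collapsing components, there are only finitely many inequivalent neck singularities with times in $[0,T]$.*

In particular, at the first singular time of any closed three-dimensional Ricci flow, $M\setminus\Sigma$ has finitely many components. The theorem rests on a local dichotomy that holds in every dimension.

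**Theorem 1.3.** *Let $(\gamma,t_0)$ be a neck singularity of a closed Ricci flow of dimension $n\ge3$, or of a three-dimensional singular Ricci flow. Then one of the following holds.*

1. *The singularity is isolated. That is, if $(\gamma_i,t_i)$ is a uniform sequence of neck singularities with $t_i\to t_0$ and $\gamma_i(t)\to\gamma(t)$ for $t<t_0$ near $t_0$, then $(\gamma_i,t_i)$ is equivalent to $(\gamma,t_0)$ for large $i$.*
2. *For some $t<t_0$, every worldline through a neighbourhood of $\gamma(t)$ is a neck singularity with time $t_0$.*

**Remark 1.4.** In dimension three uniformity is automatic (Lemma 5.1). For a corresponding statement in higher dimensions, see the neck propagation theorem of [BL]. We make no claim about singularities modelled on $\mathbb R^k\times S^{n-k}$ with $k\ge2$.

The difficulty is that a neck might be degenerate to infinite order. We extend the metric holomorphically in the axial variable and follow, from scale to scale, the largest complex domain on which it stays close to the cylinder. If this domain shrinks at a definite rate, then the singularity has finite order and is isolated. Otherwise we construct a holomorphic function which detects the unstable modes and is transported from scale to scale with extremely small errors. It vanishes to infinite order at the singularity, up to these errors, and this prevents the domain from shrinking to a point.

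The paper is organized as follows. Section 2 constructs the holomorphic extension. It uses the parameter trick of Masuda and Angenent [An], together with a localized harmonic map heat flow in the spirit of [BK1, BL]. The coupling of radius to amplitude there resembles the graphical radius of Colding and Minicozzi [CMi]. Sections 3 and 4 treat finite and infinite order respectively, and together prove Theorem 1.3. In Section 5 we deduce Theorem 1.2.

## 2 Analytic necks

We use two properties of singular Ricci flows [KL1, Sections 1 and 5], valid for each $T<\infty$.

**(S1)** The scalar curvature is proper and bounded below on $\mathcal M_{\le T}$.

**(S2)** If $x_i\in\mathcal M_{\le T}$ and $\mathrm{scal}(x_i)\to\infty$, then the parabolic rescalings normalizing $\mathrm{scal}(x_i)=1$ subconverge smoothly, backwards in time, to a $\kappa$-solution. In particular, $|\mathrm{Rm}|\le C\,\mathrm{scal}$ and $|\partial_t\mathrm{scal}|\le C\,\mathrm{scal}^2$ where $\mathrm{scal}$ is large.

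We identify points at different times along worldlines. To work **at scale $\sqrt\tau$** near $(\gamma,t_0)$ means to translate $t_0$ to $0$ and rescale so that $t_0-\tau$ becomes $-1$. All scales are assumed small, depending on the flow and on $T$.

**Lemma 2.1.** *Let $\theta,\eta\in(0,1)$, and let $\delta$ and $\tau$ be sufficiently small. Suppose that $\Phi^*g(-1)$ is $\delta$-close to $\bar g$ in $C^{10}$ on $(-1/\delta,1/\delta)\times S$. Then the worldlines through $\Phi([-1,1]\times S)$ exist up to time $-\theta^2$, and along them $\Phi^*g(t)$ is $\eta$-close to $\bar g_t$ in $C^6$.*

*Proof.* Take a sequence with $\delta,\tau\to0$. The pulled-back flows exist with bounded curvature for a definite time. This follows from (S1) and (S2), or in the closed case from Perelman's noncollapsing and pseudolocality theorems [P1]. By Shi's estimates they subconverge to a complete flow of bounded curvature starting at $\bar g$. By uniqueness [CZ], this flow is $\bar g_t$. Finitely many repetitions reach time $-\theta^2$. ∎

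We express symmetric $2$-tensors on the cylinder in $\bar g_t$-orthonormal frames. They then become functions of $x$ with values in the complex Banach space $Y$ of $C^{10,1/2}$ sections of $S^2(T^*S\oplus\mathbb R\,dx)$ over $S$.

The operator $L=\Delta_S+2\,\mathrm{Rm}_S$ on $Y$ acts as $\Delta_S+1$ on multiples of $g_S$, and as $\Delta_S$ on components involving $dx$. It is negative on trace-free tensors tangent to $S$. Its nonnegative eigenspaces are therefore spanned by:

- $g_S$, with eigenvalue $1$;
- $dx^2$, with eigenvalue $0$;
- $\ell g_S$ for first spherical harmonics $\ell$, with eigenvalue $\frac{m-2}{2m-2}$.

Write $v=u\,g_S+\varphi\,dx^2+v^\flat$, where $u,\varphi\in\mathbb C$ and $v^\flat$ is $L^2$-orthogonal to $g_S$ and $dx^2$. Let $Y^\circ=\{\varphi=0\}$, with norm $\max(|u|,\|v^\flat\|)$.

For $t\in[-1,-\theta^2]$ we use the Ricci–DeTurck flow $\partial_t\hat g=-2\,\mathrm{Ric}+\mathrm{Lie}_{W+Z}\hat g$, where $\hat g=\bar g_t+v$ and $W^k=\hat g^{ij}(\hat\Gamma-\bar\Gamma)^k_{ij}$. It reads
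$$\partial_tv=\partial_x^2v+|t|^{-1}Lv+\mathrm{Lie}_Z\bar g_t+Q(v,Z). \tag{2.1}$$
Here $Q$ is a holomorphic function of $v,\nabla v,\nabla^2v,Z,\nabla Z$. It vanishes to second order, and its coefficients are independent of $x$.

The extra field is $Z=b\,\nabla^S\ell(x)$, where $\ell(x)g_S$ is the first-harmonic component of the initial datum. Since $\nabla^2\ell=-\frac{1}{2m-2}\ell g_S$, we can choose $b=b(\theta)$ so that the linearized flow of $x$-independent data has no such component at time $-\theta^2$.

This linearized flow defines an operator $\mathcal L$ on $Y^\circ$. It multiplies $u$ by $\theta^{-2}$ and contracts $v^\flat$ by a positive power of $\theta$. We fix $a\in(0,\frac1{16})$ and $\theta$, depending only on $n$, such that
$$\theta^a\le\tfrac14,\qquad \|\mathcal Lv^\flat\|\le\theta^{4a}\|v^\flat\|. \tag{2.2}$$
Constants $C,c$ depend only on $n$ unless stated otherwise.

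Let $\mathcal P$ be the parabolic Hölder space corresponding to $C^{10,1/2}$ on $\mathbb R\times S\times[-1,-\theta^2]$. Schauder theory and the inverse function theorem give the following.

**(P1)** For small complex data, (2.1) has a unique small solution in $\mathcal P$. It depends holomorphically on the data and is bounded by a multiple of their norm. This remains true if we add a small source term, and if we replace $\partial_x$ by $\omega(x)\partial_x$ with $\omega$ complex and smoothly close to $1$. The dependence on $\omega$ is also holomorphic.

Multiplying the difference of two solutions by $1/\cosh x$ only adds bounded lower order terms to its equation. Hence we also have:

**(P2)** Two small solutions on $\{|x|<A\}$ with the same data there differ by $O(e^{-A})$ on $\{|x|\le1\}$.

**(P3)** Suppose the data have norm $O(\alpha)$ and differ from a constant $y\in Y^\circ$ by $O(\alpha(1+|x|)/A)$. Then the solution at $x=0$, $t=-\theta^2$ is $\mathcal Ly+O(\alpha^2+\alpha/A)$.

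Given the solution $\hat v$ at time $-\theta^2$, with $dx^2$-component $\hat\varphi$, we **normalize** it as follows. Multiply the metric by $\theta^{-2}$ and use the new coordinate $\zeta(x)$, where $\zeta'=\theta^{-1}(1+\hat\varphi)^{1/2}$. The result is $\bar g+v^+$ with $v^+$ taking values in $Y^\circ$. Moreover, $v^+(\zeta(x))$ is a fixed holomorphic function of $\hat v(x)$, whose linearization deletes $\hat\varphi$. Normalization is unique up to translation, and it makes sense for holomorphic $\hat v$.

Next we define a localized version of this step. Let $X$ be the Banach space of bounded holomorphic maps from the unit disc to $Y^\circ$. Fix a cutoff $\chi$ supported in $(-\frac14,\frac14)$ and equal to $1$ on $[-\frac18,\frac18]$. For small $V\in X$ and large $A$, put $v(z)=V(z/A)$. For $|z|<A/2$, let $\hat v(z)$ be the value at $x=0$, $t=-\theta^2$ of the solution with initial datum
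$$x\mapsto\chi(x/A)\,v(z+x).$$
By (P1), $\hat v$ is holomorphic in $z$. Normalize it with $\zeta(0)=0$, and set
$$\mathcal F_A(V)(\xi)=v^+(\theta^{-1/4}A\xi).$$
The maps $\mathcal F_A$ are holomorphic and uniformly bounded on a ball in $X$ independent of $A$. By (P3) and Cauchy's estimates,
$$\mathcal F_A(0)=0,\qquad\|D\mathcal F_A(0)-\Lambda\|\le C/A,\qquad\text{where }\ \Lambda V(\xi)=\mathcal LV(\theta^{3/4}\xi). \tag{2.3}$$

Fix a small $\sigma=\sigma(n)>0$, and let $\Omega\subset\mathbb C$ be the interior of the convex hull of $D(0,\sigma)\cup\{\pm1\}$. Thus $R\Omega$ is the union of the discs $D(x,\sigma(R-|x|))$ over real $|x|<R$.

**Definition 2.2.** An **analytic neck of size $R$**, at a given scale, is a local diffeomorphism $\Phi$ from $(-R,R)\times S$ into the time $-1$ slice with the following properties. The point $\gamma(-1)$ lies in $\Phi(\{0\}\times S)$, and $v=\Phi^*g(-1)-\bar g$ extends holomorphically to a map $R\Omega\to Y^\circ$ with $\|v\|\le R^{-a}$.

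**Proposition 2.3.** *There is $R_0$ with the following property. Given an analytic neck of size $R\ge R_0$ at scale $\sqrt\tau$, put*
$$R'=R-8\sqrt R,\qquad R^+=\theta^{-1}(R-R^{1-a/2}).$$
*Then there are a chart $\Phi^+$ at scale $\theta\sqrt\tau$, centred at $\gamma$, and an injective holomorphic map $\zeta$ on $R'\Omega$, real on the real axis. The tensor $v^+$ of $\Phi^+$ is holomorphic and $Y^\circ$-valued on $\zeta(R'\Omega)\supset R^+\Omega$, and the following hold.*

1. *We have $\theta\zeta'=1+O(R^{-a})$ and $\zeta(0)=O(R^{-a})$. A worldline with coordinate $|x|\le R/2$ in $\Phi$ has coordinate $\zeta(x)+O(R^{-a})$ in $\Phi^+$.*
2. *On $R'\Omega$ we have $v^+(\zeta(z))=\mathcal Lv(z)+O(R^{-2a})$.*
3. *If $A$ is large and $D(z,A)\subset R'\Omega$, then*
$$\big\|v^+(\zeta(z)+\theta^{-1/4}A\,\cdot\,)-\mathcal F_A\big(v(z+A\,\cdot\,)\big)\big\|_X\le Ce^{-A/10}.$$

*Proof.* Put $l=\sqrt R$. Errors $o(1)$ refer to $R\to\infty$ and $\tau\to0$.

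We first work on the real axis. By Lemma 2.1, $\Phi^*g(t)-\bar g_t=o(1)$ in $C^6$ on $\{|x|\le R-2l\}$. Cut off this difference, and also $Z$, near the ends of that region. This gives metrics $\tilde g_t$ on the whole cylinder. Solve
$$\partial_t\Psi=\Delta_{\tilde g_t,\bar g_t}\Psi-Z\circ\Psi,\qquad\Psi_{-1}=\mathrm{id}.$$
The identity solves this equation up to an error $o(1)$. So the contraction principle gives diffeomorphisms $\Psi_t$ that are $o(1)$-close to the identity in $C^4$.

On $\{|x|\le R-3l\}$, the tensor $v(t)=(\Psi_t)_*\tilde g_t-\bar g_t$ solves (2.1). By local Schauder estimates it is $o(1)$ in $\mathcal P$. Compare it, using (P2), with the solution having cut-off initial data. This shows that $v(t)=O(R^{-a})$ in $\mathcal P$ on $\{|x|\le R-4l\}$. There the velocity $-(W+Z)$ of $\Psi_t$ is also $O(R^{-a})$.

We now extend $v(t)$ into the complex domain. Let $\psi$ be a cutoff equal to $1$ on $\{|x|\le R-5l\}$ and supported in $\{|x|<R-4l\}$. Then $\psi v$ solves (2.1) on the whole cylinder, with a source $E=O(R^{-a})$ that vanishes on $\{|x|\le R-5l\}$.

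Let $\beta$ be a unit-scale mollification of $(R-6l-|x|)_+$. For complex $|w|<\sigma$, put $z_w(x)=x+w\beta(x)$. Consider (2.1) with $\partial_x$ replaced by $(1+w\beta')^{-1}\partial_x$, with source $E$, and with initial datum $(\psi v(-1))\circ z_w$. This datum is well defined, because $z_w$ maps the support of $\beta$ well inside $R\Omega$. It is $O(R^{-a})$ and holomorphic in $w$. By (P1), so is the solution.

For real $w$, this solution is $(\psi v)\circ z_w$, by uniqueness and the identity $E\circ z_w=E$. Hence $v(\cdot,t)$ extends holomorphically to each disc $D(x,\sigma\beta(x))$, with bound $O(R^{-a})$ in the Hölder norms in the remaining variables. These extensions agree on overlaps, and the discs cover $(R-7l)\Omega$. By analytic continuation, (2.1) holds along every horizontal segment in this domain.

Normalize the solution at time $-\theta^2$, choosing the translation so that $\gamma$ has coordinate zero. This defines $\zeta$ and $\Phi^+$ and proves (1). The inclusion $R^+\Omega\subset\zeta(R'\Omega)$ follows from $\theta\zeta(z)=z+O(R^{1-a})$.

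Finally, at any point of $D(z,A/2)$ we can apply (P2) along the horizontal segment through that point. It shows that the true solution differs by $O(e^{-A/8})$ from the function $\hat v$ used to define $\mathcal F_A$. Normalization costs at most a factor $CA$, which gives (3). The same comparison with $A=cl$, combined with (P3), gives (2). ∎

**Lemma 2.4.** *For every $R$, a neck singularity has analytic necks of size $R$ at all sufficiently small scales.*

*Proof.* Start from a $\delta$-neck, where $\delta\to0$ and $R$ is fixed. The first part of the previous proof, with $Z=0$, gives a real solution of (2.1) of size $o(1)$ on $\{|x|\le10R\}$. Cut it off outside $\{|x|\le9R\}$. Let $\beta$ be a mollification of $(4R-|x|)_+$, and use the time-dependent deformation
$$x\mapsto x+w\,\tfrac{t+1}{1-\theta^2}\,\beta(x).$$
The initial datum is now unchanged, and the equation acquires a first order term bounded in terms of $R$. So (P1) still applies once $\delta$ is small enough. At time $-\theta^2$ we obtain a holomorphic extension to $3R\Omega$ of size $o(1)$. Normalize it and restrict to $R\Omega$. ∎

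## 3 Singularities of finite order

Starting from an analytic neck at scale $\sqrt{\tau_0}$, we construct a **chain** of analytic necks $(\Phi_j,v_j)$ of sizes $R_j$ at scales $\sqrt{\tau_j}=\theta^j\sqrt{\tau_0}$. At each step, apply Proposition 2.3, call its map $\zeta_j$, and let $R_{j+1}$ be the largest $R\le R_j^+$ such that $\|v_{j+1}\|\le R^{-a}$ on $R\Omega$. The step is **limited** if $R_{j+1}<R_j^+$. Set
$$\rho_j=\theta^jR_j,\qquad\lambda_j=\rho_{j+1}/\rho_j,\qquad U_j(\xi)=R_j^a\,u_j(R_j\xi)\quad(\xi\in\Omega).$$
Thus $\rho_j$ is proportional to the unrescaled length of the neck, and $|U_j|\le1$.

Proposition 2.3(2) gives $c\le\lambda_j<1$. Together with (2.2), it also gives $R_{j+1}^a\|v^\flat_{j+1}\|\le\frac12$. So a limited step always has $\sup_\Omega|U_{j+1}|=1$, and an unlimited step has $\lambda_j=1-o(1)$. Moreover, uniformly for $\xi\in\Omega$,
$$U_{j+1}(\xi)=\theta^{-2-a}\lambda_j^a\,U_j\big(\lambda_j\xi+o(1)\big)+o(1). \tag{3.1}$$
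Here $o(1)\to0$ as $R_j\to\infty$, and the argument of $U_j$ lies in $\Omega$.

**Lemma 3.1.** *After increasing $R_0$, for every $R_1$ there is $\delta>0$ with the following property. If $R_0\le R_j\le R_1$ and $\gamma$ is the centre of a $\delta$-neck at scale $\sqrt{\tau_{j+1}}$, then $R_{j+1}\ge2R_j$.*

*Proof.* Otherwise $\lambda_j<2\theta$, so the step is limited. Then $U_{j+1}$ extends to $2\Omega$, is bounded there by $C$, and has supremum $1$ on $\Omega$. By normal families, $|U_{j+1}(\xi)|\ge c$ at some real $|\xi|\le\frac12$.

The mean of the rescaled scalar curvature over the sphere $\{x\}\times S$ is $\frac m2(1-u_{j+1}(x))+O(R_j^{-2a})$. At $x=R_{j+1}\xi$ it therefore differs from $\frac m2$ by at least $cR_1^{-a}$. This is impossible for small $\delta$. ∎

By Lemmas 2.4 and 3.1, every neck singularity has a chain that is defined for all $j\ge0$ and has $R_j\to\infty$. We fix one. It has **infinite order** if $\lambda_j\to1$, and **finite order** otherwise.

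Write $|U|_N=\sum_{q\le N}|U^{(q)}(0)|$.

**Lemma 3.2.** *Given $N\ge0$ and $c_0,\eta>0$, there are $J$ and $R_1$ with the following property. In any chain, if $R_j\ge R_1$ and $|U_j|_N\ge c_0$, then $\sup_\Omega|U_{j+J}|=1$, and $U_{j+J}$ is $\eta$-close on $\Omega$ to a polynomial of degree at most $N$. If $N=1$, then also $R_{j+J}\le R_j/2$.*

*Proof.* Put $\lambda=\lambda_j\cdots\lambda_{j+J-1}$. For fixed $J$, iterating (3.1) gives
$$U_{j+J}(\xi)=\theta^{-(2+a)J}\lambda^aU_j(\lambda\xi+o(1))+o(1).$$
Since $|U_{j+J}|_N\le C(N)$, we obtain
$$\lambda\le C(N,c_0)\,\theta^{J(2+a)/(N+a)}.$$
So $\lambda$ is small when $J$ is large. If $N=1$, then $\lambda\le\theta^J/2$ for large $J$, which is the last assertion.

Because $\lambda$ is small, some step in the block is limited. Let $U_i$ be the outcome of the last limited step. It has supremum $1$, and it is uniformly close to a multiple of $U_j(\lambda\,\cdot\,)$. A subsequent unlimited step would multiply it by $\theta^{-2-a}$, up to a uniform error $o(1)$. This contradicts $|U_{i+1}|\le1$. Hence $i=j+J$.

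Finally, the Taylor polynomial of degree $N$ of $U_j(\lambda\,\cdot\,)$ has size at least $c(N)c_0\lambda^N$, while the remainder is $O(\lambda^{N+1})$ on $\Omega$. Choose $J$ large, and then $R_1$ large. ∎

For small $\eta$, the conclusion implies $|U_{j+J}|_N\ge c_N$, where $c_N>0$ depends only on $N$ and $n$. The lemma can therefore be iterated.

**Lemma 3.3.** *Given $c_0>0$, there are $R_2$ and $\delta>0$ with the following property. If a chain has $R_0$-th condition replaced by the initial size $R\ge R_2$, and its worldline is the centre of a $\delta$-neck at all its scales, then its initial function $U$ satisfies $|U|_1<c_0$.*

*Proof.* Otherwise apply Lemma 3.2 repeatedly, with $N=1$ and $\min(c_0,c_1)$ in place of $c_0$. Take its $R_1$ so large that the chain is defined throughout each block, and put $R_2=R_1$. The size halves in each block until it falls below $R_1$. So some step has $R_i\ge R_1>R_{i+1}$, and then $R_i\le CR_1$. For small $\delta$ this contradicts Lemma 3.1. ∎

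Let $Q_j$ be the region $[-1,1]\times S$ in the chart $\Phi_j$. By Proposition 2.3, following worldlines backwards identifies $Q_{j+1}$ with a slab in $Q_j$ that is $C^1$-close to $[-\theta,\theta]\times S$. Since the charts need not be injective, we always follow a fixed lift of each worldline through them.

**Proposition 3.4.** *Suppose that the chain of $(\gamma,t_0)$ has finite order. Let $(\gamma_i,t_i)$ be a uniform sequence of neck singularities with $t_i\to t_0$, such that $\gamma_i$ passes through $Q_{j_i}$ with $j_i\to\infty$. Then, for large $i$, we have $t_i=t_0$ and $\gamma_i$ lies in every $Q_j$. In particular, alternative (1) of Theorem 1.3 holds.*

*Proof.* We first find the asymptotic profile. Along a subsequence, $\lambda_j$ stays away from $1$. Those steps are limited, so (3.1) shows that $U_j$ has a nonzero subsequential limit. Let $N$ be minimal with $\limsup|U_j|_N>0$.

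Iterate Lemma 3.2, and use (3.1) for the intermediate steps. This gives $\liminf|U_j|_N>0$. Now apply Lemma 3.2 with arbitrarily small $\eta$. The coefficients of degree less than $N$ tend to zero, and $U_j$ is real on the real axis. Hence
$$\min_\pm\ \sup_\Omega|U_j\mp\xi^N|\to0,\qquad\lambda_j\to\theta^{(2+a)/(N+a)}<1. \tag{3.2}$$

Let $x_j$ be the coordinate of $\gamma_i$ in $\Phi_j$, and set
$$\xi_j=x_j/R_j,\qquad s_j=(t_i-t_0)R_j^a/\tau_j,\qquad d_j=\max(|\xi_j|,|s_j|).$$
While $d_j\le\frac12$, we have $d_{j+1}\le Cd_j+o(1)$.

Suppose the conclusion fails for infinitely many $i$. If $t_i\ne t_0$, then $|s_j|\to\infty$. If $\gamma_i$ leaves some $Q_j$, then from that step on Proposition 2.3(1) gives $|\xi_{j+1}|\ge(1-o(1))|\xi_j|/\lambda_j$, so $|\xi_j|$ grows geometrically by (3.2). In either case $d_j$ eventually exceeds a small fixed constant $c'$.

Let $j=j(i)$ be the first such index after a fixed large one. Then $j(i)\to\infty$, and $c'\le d_j\le\frac14$ if $c'$ is small enough. Passing to a subsequence, we may assume that $(\xi_j,s_j)\to(\xi_*,s_*)\ne(0,0)$ and that the sign in (3.2) is constant.

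Now recentre $\Phi_j$ at $x_j$, and rescale by $\tau_j+t_i-t_0$ instead of $\tau_j$. This replaces $u_j$ by $u_j-s_jR_j^{-a}+O(R_j^{-2a})$. For a small dimensional constant $c''$, we obtain an analytic neck of size $c''R_j$ for $(\gamma_i,t_i)$. Its function $U$ converges, as $i\to\infty$, to
$$(c'')^a\big(\pm(\xi_*+c''\xi)^N-s_*\big).$$
The value and the first derivative of this polynomial at $\xi=0$ do not both vanish. Indeed, this is clear for $N=1$, it follows from $|s_*|<1$ for $N=0$, and for $N\ge2$ it follows from $(\xi_*,s_*)\ne(0,0)$.

The sizes of these necks tend to infinity, their scales tend to zero, and the $\gamma_i$ are uniform. The chains that they start therefore contradict Lemma 3.3.

For the last statement, a sequence as in Theorem 1.3(1) passes through $Q_{j_i}$ for some $j_i\to\infty$. A worldline lying in every $Q_j$ is equivalent to $\gamma$. ∎

## 4 Singularities of infinite order

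Throughout this section $\lambda_j\to1$, so that
$$\log(1/\rho_j)=o(j). \tag{4.1}$$
Our aim is to improve this to a positive lower bound for $\rho_j$.

Put $A_j=\theta^{-j/4}$ and $\mathcal F_j=\mathcal F_{A_j}$. Split $X=X_u\oplus X_s$, with projections $\pi_u$ and $\pi_s$. Here $X_u$ consists of the maps $p(\xi)g_S$ with $p$ a polynomial of degree at most two, normed by the sum of the absolute values of its coefficients. The space $X_s$ consists of the maps whose $u$-component has vanishing $2$-jet at $0$.

The operator $\Lambda$ in (2.3) multiplies $\xi^qg_S$ by $\theta^{-2+3q/4}$. Hence $\|\Lambda^{-1}\|\le\theta^{1/2}$ on $X_u$. By the Schwarz lemma and (2.2), $\|\Lambda\|\le\theta^{4a}$ on $X_s$. So $\Lambda$ is hyperbolic.

**Lemma 4.1.** *Given $\eta>0$, there is a ball about $0$ in $X$ on which, for all large $j$, there are holomorphic maps $\Theta_j$ with values in $X_u$ and $B_j$ with values in $\mathrm{End}(X_u)$ such that*
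$$\Theta_j(0)=0,\qquad\|D\Theta_j-\pi_u\|\le\eta,\qquad\|B_j^{-1}\|\le\tfrac12,$$
$$\Theta_{j+1}(\mathcal F_jV)=B_j(V)\,\Theta_j(V).$$

*Proof.* By (2.3), on a small ball and for large $j$, the map $E_j=\mathcal F_j-\Lambda$ has arbitrarily small Lipschitz constant. For small $y\in X_s$, the contraction principle gives a unique small bounded sequence $(V_i)_{i\ge j}$ with
$$\pi_sV_i=\Lambda^{i-j}y+\sum_{k=j}^{i-1}\Lambda^{i-1-k}\pi_sE_k(V_k),\qquad\pi_uV_i=-\sum_{k\ge i}\Lambda^{i-1-k}\pi_uE_k(V_k).$$
It is the unique small forward orbit with $\pi_sV_j=y$, and it is holomorphic in $y$. The map $\Gamma_j(y)=\pi_uV_j$ has small derivative, and $\mathcal F_j$ sends its graph into the graph of $\Gamma_{j+1}$.

Set $\Theta_j(V)=\pi_uV-\Gamma_j(\pi_sV)$. Then $\Theta_{j+1}\circ\mathcal F_j$ vanishes at $V-\Theta_j(V)$. The required identity therefore holds with
$$B_j(V)=\int_0^1D(\Theta_{j+1}\circ\mathcal F_j)\big(V-r\Theta_j(V)\big)\big|_{X_u}\,dr,$$
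and this operator is close to $\Lambda|_{X_u}$. ∎

**Proposition 4.2.** *If the chain has infinite order, then $\lambda_j\ge1-2j^{-2}$ for all large $j$.*

*Proof.* Apply Lemma 4.1 with $\eta=\theta^{2+a}/4$, and let $G_j=(1-j^{-3})R_j\Omega$. By (4.1), $R_j=\theta^{-j+o(j)}$. So for large $j$ and $z\in G_j$, the disc $D(z,2A_j)$ lies in $R_j'\Omega$. Define
$$V_j(z)=v_j(z+A_j\,\cdot\,)\in X,\qquad H_j(z)=\Theta_j(V_j(z)).$$
These are holomorphic on $G_j$, with $\|V_j\|\le R_j^{-a}$ and $|H_j|\le1$. Wherever $\zeta_j(z)\in G_{j+1}$, Proposition 2.3(3) and Lemma 4.1 give
$$H_{j+1}(\zeta_j(z))=B_j(V_j(z))\,H_j(z)+e_j(z),\qquad|e_j|\le Ce^{-A_j/10}. \tag{4.2}$$
The function $e_j$ is holomorphic. The point of (4.2) is that the nonlinear terms, which are only polynomially small in $\tau_j$, enter multiplicatively.

Each $\zeta_j^{-1}$ contracts $[-1,1]$ into itself. So there are points $z_j\in[-1,1]$ with $\zeta_j(z_j)=z_{j+1}$. Fix a large $j$, and use the variable $\xi=8(z-z_j)/(\sigma R_j)$.

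We have $\theta\zeta_i'=1+O(R_i^{-a})$, and these errors are summable. Also, $\rho_i$ is decreasing. Hence, for $j\le k\le i$, the composition $\zeta_{k-1}\circ\dots\circ\zeta_j$ maps the disc $\{|\xi|<\rho_i/\rho_j\}$ into $G_k$.

Solve (4.2) backwards from any index $J>j$, using $\|B_i^{-1}\|\le\frac12$. This gives, near $\xi=0$,
$$H_j=\sum_{i=j}^{J-1}f_i+r_J.$$
Here $f_i$ is holomorphic and bounded by $Ce^{-A_i/10}$ on $\{|\xi|<\rho_{i+1}/\rho_j\}$. The remainder $r_J$ is holomorphic and bounded by $2^{j-J}$ on $\{|\xi|<\rho_J/\rho_j\}$.

The $q$-th Taylor coefficient of $r_J$ is at most $2^{j-J}(\rho_j/\rho_J)^q$. By (4.1), it tends to zero as $J\to\infty$, for every fixed $q$. Since $\lambda_i\ge\frac12$, the Taylor coefficients $h_q$ of $H_j$ therefore satisfy
$$|h_q|\le C\sum_{i\ge j}2^{q(i+1-j)}e^{-A_i/10}.$$
As $A_i\ge(i+1-j)A_j$, this is at most $Ce^{-A_j/20}$ for $q\le A_j/20$. For the remaining $q$ we use $|h_q|\le1$. Summing, we obtain
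$$|H_j|\le Ce^{-cA_j}\quad\text{on }\{|\xi|\le\tfrac12\}. \tag{4.3}$$

The function $-\log|H_j|$ is nonnegative and superharmonic on the convex domain $G_j$. By (4.3), it is at least $cA_j$ on a disc of radius comparable to $R_j$. Every point of $(1-j^{-2})R_j\Omega$ is joined to that disc by a Harnack chain of $O(\log j)$ discs in $G_j$. Consequently
$$|H_j|\le\exp(-cj^{-C}A_j)=o(R_j^{-a})\quad\text{on }(1-j^{-2})R_j\Omega.$$
On this set we get
$$|u_j(z)|\le|\pi_uV_j(z)|\le|H_j(z)|+\eta\|V_j(z)\|\le(\eta+o(1))R_j^{-a}.$$
Proposition 2.3(2) and (2.2) now give $\|v_{j+1}\|\le(R_j/\theta)^{-a}$ on the image of this set under $\zeta_j$. That image contains $\theta^{-1}(1-2j^{-2})R_j\Omega$. The claim follows from the maximality of $R_{j+1}$. ∎

*Proof of Theorem 1.3.* If the chain has finite order, then Proposition 3.4 gives alternative (1).

Suppose it has infinite order. By Proposition 4.2, $\rho_j$ decreases to a positive limit. Choose $j_0$ large, and consider a worldline with coordinate $|x_{j_0}|\le R_{j_0}/4$ in $\Phi_{j_0}$. By Proposition 2.3(1),
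$$x_{j+1}=\theta^{-1}(1+O(R_j^{-a}))\,x_j+O(1).$$
Since $\sum R_j^{-a}<\infty$ and $\prod\lambda_j>0$, we have $|x_j|\le R_j/2$ for all $j\ge j_0$.

This worldline is thus the centre of arbitrarily good necks at the scales $\sqrt{\tau_j}$, as $j\to\infty$. By Lemma 2.1 and Shi's estimates, the same holds at the intermediate scales. This is alternative (2). ∎

## 5 Singular times in dimension three

Let $\mathcal M$ be a three-dimensional singular Ricci flow, and fix $T$. We use the classification of $\kappa$-solutions due to Brendle [Br], Brendle–Daskalopoulos–Šešum [BDS] and Bamler–Kleiner [BK2]. The universal cover of a $\kappa$-solution is one of the following:

- the shrinking cylinder;
- the Bryant soliton;
- the round sphere;
- a non-round, rotationally symmetric, positively curved solution on $S^3$, whose asymptotic soliton is the cylinder.

In the noncompact cases, all points outside a compact set are centres of necks of any prescribed quality. In the compact cases, the solution becomes round as it goes extinct [Ha].

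Fix $\delta_0$ so small that the Ricci tensor at the centre of a $2\delta_0$-neck is not a multiple of the metric. The next lemma is a variant of the neck stability theorem of [KL1].

**Lemma 5.1.** *There is $\tau_*>0$ with the following property. Suppose that $p\in\mathcal M_t$, $t\le T$, is the centre of a $\delta_0$-neck at scale $\sqrt\tau$, with $\tau\le\tau_*$. Then its worldline $\gamma$ exists on $[t-\tau_*,t]$, and $\mathrm{scal}(\gamma(t-s))$ is comparable to $(s+\tau)^{-1}$.*

*Moreover, for every $\delta$ there are $C_\delta$ and $\tau_\delta$, independent of $p$, such that $\gamma(t-s)$ is the centre of a $\delta$-neck at scale $\sqrt s$ whenever $C_\delta\tau\le s\le\tau_\delta$.*

*Proof.* First consider a simply connected $\kappa$-solution and a point $p$ at which $\mathrm{Ric}$ is not a multiple of the metric. We claim that the rescalings by $|t|^{-1}$ at $(p,t)$ converge to the cylinder as $t\to-\infty$.

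We may assume that the solution has one or two tips, and $p$ is not one of them. All curvature-normalized limits as $t\to-\infty$ are noncompact. So at a tip $o$ the limit is the Bryant soliton, based at its tip.

Put $D(t)=\mathrm{scal}(o,t)^{1/2}d_t(p,o)$. On the Bryant soliton, $\mathrm{Ric}>0$ and the scalar curvature at the tip is constant. Hence, for each $D_0$ and all very negative $t$,
$$\partial_t\log D\le-c(D_0)\,\mathrm{scal}(o,t)\quad\text{whenever }D\le D_0.$$
Since $\mathrm{scal}(o,t)\ge c/|t|$, it follows that $D\to\infty$ as $t\to-\infty$.

A limit based at $p$ therefore cannot be the Bryant soliton. Indeed, the nondegenerate maximum of its scalar curvature would give an isolated critical point, hence a tip, at bounded rescaled distance from $p$. So the limit is the cylinder. Then $\partial_t\,\mathrm{scal}^{-1}\to-1$ along the worldline, and the claim follows.

By the claim, (S2) and a contradiction argument, there are $C_*$ and $\tau_*$ with the following property. For $p$ as in the lemma, there is $s\in[2\tau,C_*\tau]$ such that $\gamma$ exists on $[t-s,t]$, has curvature comparable to $\tau^{-1}$ there, and is the centre of a $\delta_0$-neck at scale $\sqrt s$ at time $t-s$. Iterating this proves the first assertion.

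If the second assertion fails, there are counterexamples with $s_i\to0$ and $s_i/\tau_i\to\infty$. Translate $t$ to $0$ and rescale by $s_i^{-1}$. At time $-1$ the limit is a $\kappa$-solution. As in Lemma 2.1, the convergence extends forwards for as long as the limit has bounded curvature.

Along the limit worldline the curvature is comparable to $|t|^{-1}$, and there are $2\delta_0$-necks at times arbitrarily close to $0$. This excludes the Bryant soliton, which is eternal, and the compact solutions, which become round. So the limit is a quotient of the cylinder with singular time $0$, a contradiction. ∎

Together with (S1), the lemma has the following consequence.

**(C)** The neck singularities with times in $[0,T]$ form a uniform family, and every sequence of them subconverges to a neck singularity. Likewise, suppose that $p_i\in\mathcal M_{t_i}$ are centres of $\delta_0$-necks with scales tending to zero, and $t_i\to t_0$. Then their worldlines subconverge, on $(t_0-\tau_*,t_0)$, to a neck singularity with time $t_0$.

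**Lemma 5.2.** *A neck singularity whose chain has infinite order lies on a collapsing component.*

*Proof.* Let $t_0$ be its time. Let $\mathcal N\subset\mathcal M_{t_0-\tau_*/2}$ be the set of points on neck singularities with time $t_0$. By (C), this set is compact. Our singularity lies in its interior, by the proof of Theorem 1.3. It suffices to show that the interior is closed.

Let $\gamma$ be a limit of interior points. If its chain has infinite order, then it is itself an interior point. Otherwise, Proposition 3.4 shows that all worldlines of $\mathcal N$ near $\gamma$ lie in every $Q_j$. This includes a nonempty open set of them.

Along these worldlines $\mathrm{scal}=(1+o(1))/(t_0-t)$, uniformly. So at time $t_0-\tau_j$ the open set has volume at least $\tau_j^{1+o(1)}$. But $Q_j$ has volume $O(\tau_j^{3/2})$, a contradiction. ∎

*Proof of Theorem 1.2.* We prove the three assertions in reverse order.

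*Assertion (3).* If it fails, there is a sequence of pairwise inequivalent neck singularities, no two of them on the same collapsing component. By (C), it subconverges to a neck singularity. If the chain of the limit has finite order, we contradict Proposition 3.4. If it has infinite order, we contradict Lemma 5.2.

*Assertion (2).* Suppose that $\mathcal M_{t_0}$ has infinitely many components $N_i$. By (S1), their minimal scalar curvatures tend to infinity.

We claim that some worldline $\gamma_i$ through $N_i$ is the centre of a $\delta_0$-neck, at a scale tending to zero and at a time $t_i\le t_0$ with $t_i\to t_0$. This is clear if $N_i$ contains such a centre. If it does not, then by (S2) it is closed and positively curved, with bounded ratio $\max\mathrm{scal}/\min\mathrm{scal}$.

In that case, fix a large $q$. Follow $N_i$ backwards until either a neck appears or $\min\mathrm{scal}=q$. This takes time $O(1/q)$, since $\min\mathrm{scal}$ grows at least at the rate $\frac23(\min\mathrm{scal})^2$. The second possibility occurs for only finitely many $i$. Indeed, the space-time regions swept out by different $N_i$ are disjoint, and $\{\mathrm{scal}=q\}\cap\mathcal M_{\le t_0}$ is covered by finitely many small connected product neighbourhoods. Letting $q\to\infty$ proves the claim.

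By (C), the $\gamma_i$ subconverge to a neck singularity $(\gamma,t_0)$. It does not lie on a collapsing component, because the $\gamma_i$ survive to time $t_0$. So its chain has finite order. By Proposition 3.4, we can fix $j_0$ such that every neck singularity passing through $Q_{j_0}$ with time at most $t_0$ lies in $\bigcap_jQ_j$.

Each set $Q_j\setminus Q_{j+1}$ consists of two shells, so $Q_{j_0}\setminus\bigcap_jQ_j$ has two path components. For large $i$, the worldline $\gamma_i$ passes through one of them. Hence we can join two different worldlines $\gamma_i$ and $\gamma_{i'}$ by a path in $Q_{j_0}\setminus\bigcap_jQ_j$.

This path cannot survive to time $t_0$, because $N_i\ne N_{i'}$. So its curvature first becomes unbounded at some time $t'\le t_0$, while the curvature at its endpoints stays bounded. Rescale at points of maximal curvature on the path. The limit $\kappa$-solution is noncompact, and the path leaves every compact subset of it. The path therefore contains centres of $\delta_0$-necks with scales tending to zero. By (C), it contains a neck singularity with time $t'$. This contradicts the choice of $j_0$.

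*Assertion (1).* By (3), only finitely many times in $[0,T]$ carry a neck singularity. Let $(t_1,t_2)\subset[0,T]$ be an interval containing none of them. It suffices to show that it contains only finitely many singular times.

By (C), the scales of $\delta_0$-necks are bounded below on each compact subinterval. By (S2), every point of sufficiently high curvature in such a subinterval lies in a closed, positively curved component with bounded curvature ratio. It follows from (S1) that all components of $\mathcal M_t$, for $t\in(t_1,t_2)$, are closed.

Going forwards, such a component stays smooth until time $t_2$ or until it becomes extinct [Ha]. Going backwards, it stays smooth for all $t>t_1$, because its minimal scalar curvature is nondecreasing in time. Thus $\mathcal M_{(t_1,t_2)}$ is a disjoint union of smooth closed flows $N\times(t_1,t_N)$.

Each $N$ has a worldline that extends back to time $t_1$. If the curvature of $N$ stays bounded as $t\searrow t_1$, this follows from (S1). Otherwise, since its minimal scalar curvature stays bounded, (S2) provides $\delta_0$-necks of arbitrarily small scale at times close to $t_1$, and Lemma 5.1 applies.

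Worldlines from different $N$ reach different components of $\mathcal M_{t_1}$, because a path in that slice survives for a short time. By (2), there are only finitely many $N$. The only singular times in $(t_1,t_2)$ are their extinction times $t_N$. ∎
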